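\documentclass{amsart}
\usepackage{amssymb}

\def\g{\mathfrak g}
\def\k{\mathfrak k}
\def\n{\mathfrak n}
\def\p{\mathfrak p}
\def\a{\mathfrak a}
\def\u{\mathfrak u}
\def\C{\mathbb C}
\def\R{\mathbb R}
\def\D{\mathbb D}
\def\T{\mathbb T}
\def\E{\mathbb E}
\def\M{\mathbb M}
\def\bd{\mathbf d}
\def\Ad{\mathrm{Ad}}
\def\tr{\operatorname{tr}}
\def\Re{\operatorname{Re}}
\def\Im{\operatorname{Im}}
\def\eps{\varepsilon}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem*{defn}{Definition}
\theoremstyle{remark}
\newtheorem*{remark}{Remark}
\numberwithin{equation}{section}

\begin{document}
\title[Brownian loops and Cartan duality]{Brownian loops in symmetric spaces,
Cartan duality, and multifractal eigenfunctions}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Birkhoff factorization turns a generic loop in a compact symmetric space $U/K$
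into a loop in the noncompact dual $G_0/K$. We determine what this map does to
Wiener measure at high temperature. The horospherical coordinate of the dual
loop converges, at every mesoscopic resolution, to a Gaussian free field. The
exponential moments of the dual loop grow with exponents which are Laplace
eigenvalues of $G_0/K$, up to a freezing transition. The same method solves a
disordered eigenvalue problem. If the symbol of a Toeplitz operator is a
Brownian loop in a conjugacy class of Hermitian $N\times N$ matrices, then its
eigenfunctions are multifractal, with dimensions exactly $D_q=1-q/N$ for
$0<q\le\sqrt N$, independently of the class and of the energy.
\end{abstract}

\keywords{Symmetric spaces, loop groups, Wiener measure, Toeplitz operators,
multifractality}
\maketitle

\setcounter{section}{-1}
\section{Introduction}

Let $X=U/K$ be an irreducible symmetric space of compact type, with $U$ simply
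connected. Write $G$ for the complexification of $U$, $G_0$ for the real form
with maximal compact subgroup $K$, and $\sigma$ for the conjugation fixing
$G_0$. Both $X$ and $X_0=G_0/K$ carry the homogeneous Poisson structures of
Evens and Lu \cite{EL}. Caine and Pickrell \cite{CP} proved that Iwasawa
factorization identifies the Hamiltonian system of $X_0$ with the generic
Hamiltonian system of $X$, and Pickrell \cite{Pi2} carried this over to loop
spaces. Up to constant isometries, loops are identified as follows. A loop
$\gamma=uK$ in $X$ is \emph{generic} if its Cartan image factors on the unit
circle $\T$ as
\begin{equation}\label{factor}
\phi=uu^{-\sigma}=bb^{-\sigma},
\end{equation}
where $b$ is a holomorphic map from the disk $\D$ to $G$. The \emph{dual loop}
is then $b^{-1}uK$, a loop in $X_0$.

The purpose of this geometry was integration over loop space. Wiener measure on
loops in $X$ at temperature $L$ has limit points as $L\to\infty$ which are
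invariant under the loop group \cite{Pi1}, and the Hamiltonian systems were used
to predict integrals for these limits. The limits live on generalized loops.
Pickrell raised the possibility that they have a free field description
(\cite[\S3]{Pi1}), and the question of how far a typical sample is from being a
function (\cite{Pi3}). We answer both questions asymptotically, along the Wiener
measures themselves, for every $X$.

The answer to the second is expressed through the geometry of $X_0$. Put
\begin{equation}\label{Psi}
\Psi(\beta)=\beta^2\quad(0\le\beta\le1),\qquad \Psi(\beta)=2\beta-1\quad(\beta\ge1).
\end{equation}
Let $\bd(\zeta)$ be the vector valued distance from the point $\zeta$ of the
dual loop to the center of that loop, and let $\rho$ be the half sum of the
positive restricted roots. For dominant $\lambda$ we prove that, in probability,
\begin{equation}\label{introA}
\int_\T e^{\langle\lambda,\bd\rangle}\,dm=L^{2\langle\lambda,\rho\rangle+\Psi(|\lambda|)+o(1)},
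\end{equation}
where lengths are measured by the Killing form. For $|\lambda|\le1$ the exponent
is the Laplace eigenvalue $\langle\lambda,\lambda+2\rho\rangle$ of $X_0$. Thus
the dual of a Brownian loop of duration $L$ in $X$ is spread out like Brownian
motion in $X_0$ at time $\log L$. The answer to the first question is that the
horospherical coordinate of $b$ converges to a Gaussian free field.

The method also applies to a problem of Anderson type. Let $S$ be a Brownian
loop in a conjugacy class of Hermitian $N\times N$ matrices, for example a
Grassmannian. The Toeplitz operator with symbol $S$ has on the order of $L$
eigenvalues in each interval lying strictly between consecutive eigenvalues of
the class. We prove that all but a vanishing fraction of the corresponding
normalized eigenfunctions satisfy
\begin{equation}\label{introB}
\int_\T|\psi|^{2q}\,dm=L^{q(q-1)/N+o(1)},\qquad 0<q\le\sqrt N,
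\end{equation}
and we find the linear exponent which takes over for larger $q$. Extended states
would have exponent $0$, and localized states exponent $q-1$. So these operators
are critical throughout an interval of energies, and their fractal dimensions
are $D_q=1-q/N$.

Multifractality is the expected signature of an Anderson transition; see
\cite{EM}. Parabolic exponents were derived by field theoretic methods for Dirac
fermions in a random nonabelian gauge field (\cite{MCW}, \cite{Ca}), and
exponents proportional to a Casimir eigenvalue are predicted from conformal
invariance in \cite{KCGM}. The rigorous literature treats other models, such as
singular billiards (\cite{KU}; see also \cite{KU2}), the Rosenzweig--Porter
ensemble (\cite{SW}), and power-law band matrices (\cite{FYY}).

The closest mathematical work is that of Baverez. In the group case he
constructed measures of positive level \cite{Ba1}, and a multiplicative chaos
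from them in the $L^2$ regime \cite{Ba2}, leaving its multifractal spectrum
open. The trace calculations in Lemmas \ref{dualcalc} and \ref{eigencalc} are
versions of the Knizhnik--Zamolodchikov argument \cite{KZ}, which \cite{Ba2}
makes rigorous for those measures. Our setting differs in two ways. Wiener
measure is only asymptotically invariant, so the errors must be controlled down
to the correlation length. Moreover, for a symmetric space the equations do not
close on general observables. We show that they close on horospherical functions
of $X_0$, and on eigenfunctions.

Section \ref{Background} collects the facts about Wiener measure which we need,
together with a lemma which compares boundary values with interior values.

In Section \ref{Exponents} we show that an approximate Ward identity determines
all the exponents.

In Section \ref{Dual} we establish this identity for the dual loop, and prove
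(\ref{introA}) and the free field limit (Theorem \ref{dualtheorem}).

In Section \ref{Eigen} we establish it for eigenfunctions and prove
(\ref{introB}) (Theorem \ref{eigentheorem}). There we also observe that, for a
Grassmannian, the squared eigenfunctions are eigenvectors of the Evens--Lu
Poisson tensor.

\section{Background and Notation}\label{Background}

We write $dm$ for normalized arc length on any circle, $P_+$ for the projection
of $L^2(\T)$ onto the Hardy space $\mathsf H_+$, and $\mathsf H_-$ for the
complement. The Toeplitz operator with matrix symbol $S$ is
$T=P_+S|_{\mathsf H_+}$. If $S$ is H\"older continuous and pointwise invertible,
then $T$ is Fredholm. It is invertible exactly when $S=g_-g_+$, where $g_+$ and
$g_-$ are H\"older, invertible, and holomorphic inside and outside $\T$
respectively. The normalized factors depend analytically on $S$ (\cite{CG},
\cite[Ch.~8]{PS}). For $z\in\D$ put
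\[
k_z(w)=\frac z{w-z},\qquad l_z(w)=\frac{z\bar w}{1-z\bar w}.
\]
These agree on $\T$, where $k_z(\zeta)=\sum_{n\ge1}z^n\zeta^{-n}$. Given a
radius $r$, we always write $\delta=1-r^2$.

In this section and the next, $X$ is any compact connected Riemannian manifold,
embedded in a Euclidean space, on which a compact connected group $U$ acts by
isometries. Let $W$ be the Wiener probability measure on free loops, for the
generator $\frac L2\Delta$ and period $2\pi$, where $L\ge10$. Expectation is
denoted by $\E$, the norm of $L^j(W)$ by $\|\cdot\|_j$, and the H\"older
seminorm of exponent $1/3$ by $[\,\cdot\,]$. Constants $C$ do not depend on $L$.
The next lemma is a form of the asymptotic invariance found by the Malliavins
\cite{MM}.

\begin{lemma}\label{wiener}$\phantom{a}$
\begin{enumerate}
\item[(a)] $\|\gamma(\zeta)-\gamma(\zeta')\|_j\le C(jL|\zeta-\zeta'|)^{1/2}$ and
$\|[\gamma]^3\|_j\le C_jL\log L$.
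\item[(b)] If $g\colon\T\to U$ is smooth, then $g_*W=D_gW$. The norm $\|D_g\|_2$
is bounded in terms of $\sup|g'|$, and $D_g\to1$ in $L^2$ as $\sup|g'|\to0$.
\item[(c)] If $\eta\colon\T\to\u$ is smooth, then $t\mapsto D_{\exp t\eta}$ is
differentiable in $L^1$. Its derivative $\Sigma(\eta)$ at $0$ is linear in
$\eta$, and $\|\Sigma(\eta)\|_j\le C(j/L)^{1/2}\|\eta'\|_{L^2(\T)}$.
\end{enumerate}
\end{lemma}

\begin{proof}
Let $P_{xy}$ be the unnormalized bridge measure of duration $\pi$. Then $W$ is
proportional to $\iint P_{xy}\otimes P_{yx}\,dx\,dy$. Each half of the loop
therefore has a density, bounded uniformly in $L$, relative to stationary
Brownian motion $\iint P_{xy}\,dx\,dy$. An increment of the latter over time $h$
is bounded, and is a martingale with bracket $O(Lh)$ plus a drift $O(Lh)$. This
gives the first bound in (a). By chaining, the modulus of continuity is at most
$\min\{C,\Xi\,(Lh\log(10/h))^{1/2}\}$, where the moments of $\Xi$ are bounded
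uniformly in $L$. Considering $h\ge L^{-4}$ and $h\le L^{-4}$ separately gives
the second bound.

For stationary Brownian motion, $g\gamma$ is a Brownian motion whose drift is
the Killing field $V$ of $g'g^{-1}$. Its Girsanov density is
$\exp(L^{-1}\int\langle V,d\gamma\rangle-(2L)^{-1}\int|V|^2)$. Since $U$
preserves volume, this formula disintegrates over almost every pair of
endpoints. Hence $D_g$ is the product of the densities for the two halves, and
$\Sigma(\eta)=L^{-1}\int\langle\eta'\cdot\gamma,d\gamma\rangle$. The assertions
follow from the usual estimates for martingales with bounded bracket, applied on
each half.
\end{proof}

Call a bounded functional $F$ \emph{admissible} if, for each smooth $\eta$, the
function $t\mapsto F(e^{t\eta}\gamma)$ is Lipschitz on $[-1,1]$, with a constant
which is polynomial in $[\gamma]$. By Fubini and quasi-invariance, its
derivative $\partial_\eta F$ at $0$ exists almost surely, and (c) gives
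\begin{equation}\label{ibp}
\E\,\partial_\eta F=\E\,F\,\Sigma(\eta).
\end{equation}
We extend both sides complex linearly in $\eta$. For a unit vector $x\in\u^\C$
and $|z|=r$, let $\Sigma_r$ be the maximum of $|\Sigma(k_zx)|$ over all such $x$
and $z$. Then
\begin{equation}\label{score}
\|\Sigma(k_zx)\|_j\le Cr\,(j/L)^{1/2}\delta^{-3/2},\qquad
\|\delta\Sigma_r\|_{\log L}\le C\Big(\frac{\log L}{L\delta}\Big)^{1/2}\quad(\delta\ge L^{-2}).
\end{equation}
The second bound follows from the first because $|\Sigma(k_zx)|^j$ is
subharmonic in $z$. Here, and often below, we use the Poisson inequality for
subharmonic $h\ge0$:
\begin{equation}\label{poisson}
\max_{|z|=r}h\le \frac C\delta\int_{|z|=r'}h\,dm\qquad\text{if }1-r'\le\tfrac12(1-r).
\end{equation}

\begin{lemma}\label{nullsets}
Let $g_t=e^{t\eta_1}\cdots e^{t\eta_n}$, and let $A$ be a Borel set of loops.
Suppose that for each $\gamma\in A$ we have $g_t\gamma\notin A$ for all small
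$t>0$. Then $W(A)=0$.
\end{lemma}

\begin{proof}
By Lemma \ref{wiener}(b) and approximation by continuous functions,
$1_A\circ g_t\to1_A$ in $L^1$. On $A$ the pointwise limit is $0$.
\end{proof}

\begin{lemma}\label{polynomial}
Let $f\colon X\to GL(V)$ be smooth. Suppose that $\psi\in\mathsf H_+\otimes V$
and that $f(\gamma)^{-1}\psi$ has no positive Fourier modes. Then there is a
$V$-valued polynomial $\mathsf p$, of degree at most $\kappa=C(1+[\gamma]^3)$,
such that $\frac12|\psi|\le|\mathsf p|\le\frac32|\psi|$ on the closed disk. The
constant is uniform for $f$ in a compact family.
\end{lemma}

\begin{proof}
Write $f$ for $f(\gamma)$, and use the Banach algebra norm
$\|y\|=\sup|y|+n^{-1/3}[y]$. Let $M$ be the Fourier multiplier which is $0$ at
frequencies $\le0$, is $1$ at frequencies $\ge n$, and is linear in between. It
is a sum of tent multipliers $M_j$, $j\ge0$, peaked at $2^jn$. Jackson's
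inequality gives $\sup|M_jy|\le C2^{-j/3}\|y\|$. Bernstein's inequality then
gives $\|My\|\le C\|y\|$, with $C$ independent of $n$.

Let $f_0$ be the $n$th Fej\'er mean of $f$. If $n$ is a large multiple of
$1+[\gamma]^3$, then $e=ff_0^{-1}-1$ has small norm, so the equation
$y=-(1+My)e$ has a small solution. The function $g=1+My$ is holomorphic in $\D$,
and $|g-1|\le\frac12$. Moreover $gf=(1+My-y)f_0$ has no frequencies above $2n$.
Take $\mathsf p=g\psi=(gf)(f^{-1}\psi)$.
\end{proof}

\section{Ward Identities and Exponents}\label{Exponents}

In both applications we will meet a subharmonic function $\Phi$ on $\D$, which
depends on the loop, and derivations $\nabla_z$ such that
\begin{equation}\label{kernel}
\nabla_z\Phi(w)=\omega(z,w)\big(k_z(w)-l_z(w)\big)-k_z(w)+\mathcal C(z),
\qquad \mathcal C(z)=\int_\T k_z\,d\mu .
\end{equation}
Here $\mu$ is a probability measure, $0\le\omega\le1$, and $1-\omega$ vanishes
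to second order on the diagonal. The Ward identity will say that, for certain
constants $Q\ge0$ and $\beta_0$, the expression
\begin{equation}\label{ward}
\mathcal W_zF=\nabla_zF+F\cdot\Big(z\partial_z\Phi(z)-\frac{Q|z|^2}{1-|z|^2}-\beta_0\,\mathcal C(z)\Big)
\end{equation}
has the same mean as $F\,\Sigma(k_zx)$, for a random $x$ of norm at most $1$.

Parameterize the radius by $\delta=\frac34e^{-s\ell}$, $0\le s\le1$. Choose
$\ell\sim\log L$ so that $s=1$ corresponds to
\[
\delta=L^{-1}(\log L)^{-1/3}.
\]
For $\beta>0$ define, with all integrals over the circle of radius $r$,
\begin{gather*}
y_\beta=\log\int e^{\beta\Phi}dm,\qquad p=e^{\beta\Phi-y_\beta},\qquad Y_\beta(s)=y_\beta/\ell,\\
\mathcal A=\frac\delta2\iint\omega(z,w)\frac{1-r^4}{|1-z\bar w|^2}\,p(z)p(w)\,dm\,dm,\qquad
\mathcal R=\frac\delta2\int(1+2\Re\mathcal C)\,p\,dm,\\
\mathcal D=\beta^2+Q\beta-\beta^2\mathcal A+\beta\beta_0\mathcal R .
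\end{gather*}
The kernel in $\mathcal A$ is a Poisson kernel, and $1+2\Re\mathcal C$ is the
Poisson integral of $\mu$. Therefore
\begin{equation}\label{overlap}
0\le\mathcal A\le1,\qquad 0\le\mathcal R\le2,\qquad \mathcal A,\ \mathcal R\le\delta\max p .
\end{equation}
The quantity $\mathcal A$ plays the role of the overlap in the theory of
directed polymers (cf.\ \cite{DS}).

\begin{lemma}\label{calculation}
Let $F_z=\beta f'(y_\beta)p(z)$. Then, for $r\ge\frac12$,
\[
\frac\delta{r^2}\Re\int_{|z|=r}\mathcal W_zF_z\,dm
=\frac1\ell\frac d{ds}f(y_\beta)-\mathcal Df'-\beta^2(\mathcal A-\mathcal R)f''
+O\big(\delta(|f'|+|f''|)\big).
\]
\end{lemma}

\begin{proof}
We have $2\Re\int F_z\,z\partial_z\Phi\,dm=r\partial_rf(y_\beta)$ and
$\ell^{-1}\partial_s=(\delta/2r^2)\,r\partial_r$. By the chain rule,
\[
\nabla_zF_z=\beta^2p(z)\Big(f'\,\nabla_z\Phi(z)+(f''-f')\int\nabla_z\Phi(w)\,p(w)\,dm(w)\Big).
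\]
If $|w|=|z|$, then $2\Re k_z(w)=-1$, so the singular part of (\ref{kernel}) is
imaginary:
\[
2\Re\nabla_z\Phi(w)=1+2\Re\mathcal C(z)-\omega(z,w)\frac{1-r^4}{|1-z\bar w|^2}.
\]
At $w=z$ the last term is $(1+r^2)/\delta$. Now substitute into (\ref{ward}).
\end{proof}

\begin{defn}
A \emph{Ward system} is a family of measures $\M=\M_L$, each governing a loop
$\gamma$ and a function $\Phi$, with the following properties.
\begin{enumerate}
\item[(1)] The law of $\gamma$ has a density which is bounded in $L^2(W)$,
uniformly in $L$.
\item[(2)] $\Phi=\sum c_i\log|\psi_i|$, where the finitely many $c_i\ge0$ are
fixed and the $\psi_i\neq0$ are as in Lemma \ref{polynomial}.
\item[(3)] There are quantities $\mathcal A,\mathcal R$ satisfying
(\ref{overlap}) and $\beta_0\mathcal R\ge0$, such that for all $\beta>0$,
$c\in\R$, $0\le s_0<s_1\le1$, and smooth $f$ with $f,f',f''$ bounded,
\begin{equation}\label{W}
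\M f\,\Big|_{s_0}^{s_1}=\ell\int_{s_0}^{s_1}
\M\big[(\mathcal D-c)f'+\beta^2(\mathcal A-\mathcal R)f''+\mathcal E\big]\,ds .
\end{equation}
Here $f,f',f''$ are evaluated at $y_\beta-c\ell s$, and
$|\mathcal E|\le C(|f'|+|f''|)\,\delta(1+\Sigma_r)$.
\end{enumerate}
\end{defn}

In this context $o(1)$ denotes a quantity which tends to $0$ in $\M$-measure.

\begin{lemma}\label{comparison}
A Ward system has the following properties.
\begin{enumerate}
\item[(a)] If $Y_\beta(s_0)\ge y+o(1)$, and $\mathcal D\ge c+o(1)$ for each
$s\in(s_0,s_1)$, then $Y_\beta(s_1)\ge y+c(s_1-s_0)+o(1)$. The same holds with
all three inequalities reversed.
\item[(b)] If $s<s'$, then
$\beta\ell^{-1}\max_{|z|=r(s)}\Phi\le Y_\beta(s')+s+o(1)$.
\item[(c)] $\ell^{-1}\log\int_\T e^{\beta\Phi}dm=Y_\beta(1)+o(1)$ and
$\ell^{-1}\max_\T\Phi\le Y_1(1)+1+o(1)$.
\end{enumerate}
\end{lemma}

\begin{proof}
Take $f=g(\,\cdot\,/\ell)$ in (\ref{W}). By (\ref{score}) and the choice of
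$\ell$, we have $\int_0^1\M\,\delta(1+\Sigma_r)\,ds=O(\ell^{-1/3})$. Hence
\begin{equation}\label{slow}
\M g(Y_\beta-cs)\Big|_{s_0}^{s_1}
=\int_{s_0}^{s_1}\M\big[(\mathcal D-c)\,g'(Y_\beta-cs)\big]ds+O(\ell^{-1/3}).
\end{equation}
Part (a) follows by bounded convergence, with $g$ a smooth monotone
approximation to the indicator of a half line. Part (b) is (\ref{poisson}).

For (c), replace the $\psi_i$ by the polynomials $\mathsf p_i$. This changes
$\Phi$ by $O(1)$. The function $\sum c_i\log|z^{-\kappa}\mathsf p_i|$ is
subharmonic on the sphere minus the origin. So in passing from radius $r$ to
radius $1$, both $y_\beta$ and $\max\Phi$ increase by at most
$O(1+\kappa\delta)$, and neither decreases. When $\delta$ is a constant multiple
of $L^{-1}(\log L)^{-1/3}$, Lemma \ref{wiener}(a) shows that $\kappa\delta$ has
order at most $\ell^{2/3}$. Together with (\ref{poisson}) this proves (c).
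\end{proof}

\begin{proposition}\label{engine}
Suppose that a Ward system satisfies, for each $s\in(0,1]$,
\[
{\rm(i)}\ \ Y_1(s)\le(1+Q)s+o(1),\qquad\qquad
{\rm(ii)}\ \ \ell^{-1}\max_{|z|=r(s)}\Phi\ge o(1).
\]
Then, for all $\beta>0$,
\[
\int_\T e^{\beta\Phi}dm=L^{Q\beta+\Psi(\beta)+o(1)},\qquad \max_\T\Phi=(Q+2+o(1))\log L .
\]
\end{proposition}

\begin{proof}
By (i) and Lemma \ref{comparison}(b), for $0<s<1$,
\begin{equation}\label{maxbound}
\ell^{-1}\max_{|z|=r(s)}\Phi\le(Q+2)s+o(1).
\end{equation}
Consequently, for $0<s<1$,
\begin{equation}\label{weight}
\ell^{-1}\log(\delta\max p)\le\big(\beta(Q+2)-1\big)s-Y_\beta(s)+o(1).
\end{equation}
By (ii), Lemma \ref{comparison}(b) and (\ref{maxbound}), we have
$|Y_\beta(s_0)|\le Cs_0+o(1)$. So, letting $s_0\downarrow0$, we may use Lemma
\ref{comparison}(a) with initial value $0$. Since $\mathcal D\ge Q\beta$, this
gives $Y_\beta(s)\ge Q\beta s+o(1)$.

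We claim that
\begin{equation}\label{parabola}
Y_\beta(s)=(\beta^2+Q\beta)s+o(1)\qquad(0<s\le1)
\end{equation}
for all $\beta<1$. Suppose this is known for $0<\beta<\beta_1$, where
$0\le\beta_1<1$. Since $Y_\beta$ is convex in $\beta$,
\begin{equation}\label{tangent}
Y_\beta(s)\ge(Q\beta+2\beta\beta_1-\beta_1^2)s+o(1)\qquad(\beta\ge\beta_1).
\end{equation}
For $\beta_1=0$ this is the bound just proved. The right side of (\ref{weight})
is then at most $(1-\beta_1)(2\beta-1-\beta_1)s+o(1)$. If
$\beta<\frac12(1+\beta_1)$, it follows from (\ref{overlap}) that $\mathcal A$
and $\mathcal R$ are $o(1)$, and Lemma \ref{comparison}(a) yields
(\ref{parabola}). Iterating $\beta_1\mapsto\frac12(1+\beta_1)$ proves the claim.

Lemma \ref{comparison}(c) now gives the result for $\beta<1$, and the upper
bound for $\max_\T\Phi$. For $\beta\ge1$ the lower bound is (\ref{tangent}) with
$\beta_1=1$. The upper bound follows from
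$\int e^{\beta\Phi}\le e^{(\beta-1)\max\Phi}\int e^\Phi$. Letting
$\beta\to\infty$ gives the lower bound for the maximum.
\end{proof}

\section{The Dual Loop}\label{Dual}

Now $X=U/K$ is as in the Introduction, $\Theta$ is its involution, and
$\langle\cdot,\cdot\rangle$ is the Killing form of $\g$. The conjugation fixing
$\u$ is $x\mapsto-x^*$. Fix an Iwasawa decomposition $\g_0=\k+\a+\n_0$, with
$\a$ maximal abelian in $\p$. Let $\n=\n_0^\C$, and define $\rho\in\a$ by
$2\langle\rho,\lambda\rangle=\tr(\mathrm{ad}\,\lambda|_\n)$. Extend these
choices to an Iwasawa decomposition $g=u(g)e^hn$ of $G$, and let $H(g)$ be the
orthogonal projection of $h$ to $\a$. On $G_0$ this is the usual horospherical
coordinate.

By the Cartan--Helgason theorem (\cite[Ch.~V]{He}), for dominant $\lambda$,
\begin{equation}\label{CH}
\langle\lambda,H(g)\rangle=\sum c_i\log|gv_i|,\qquad c_i\ge0,
\end{equation}
where $v_i$ is a highest weight vector of a representation spanned by $Kv_i$.
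Likewise $2\langle\rho,H(g)\rangle=\log|gv|$, where $v$ spans
$\bigwedge^{\rm top}\n$.

The factor $b$ in (\ref{factor}) is unique up to right multiplication by $G_0$,
by Schwarz reflection. We use two normalizations, each unique up to $K$.
\begin{list}{$\bullet$}{}
\item The factor is \emph{centered} if $b(0)\in U\exp(i\k)$. This can be
arranged by Mostow's decomposition $G=U\exp(i\k)\exp(\p)$. For centered $b$ and
$\zeta\in\T$, define a dominant $\bd(\zeta)\in\a$ by
$b(\zeta)\in Ue^{\bd(\zeta)}K$.
\item The factor is \emph{based} if $b(1)\in U$. We extend $\E$ to functionals
of the based factor by averaging over $K$.
\end{list}

\begin{theorem}\label{dualtheorem}
Almost every loop is generic. As $L\to\infty$ the following hold.
\begin{enumerate}
\item[(a)] For every dominant $\lambda\in\a$, in probability,
\[
\frac1{\log L}\log\int_\T e^{\langle\lambda,\bd\rangle}dm\to2\langle\lambda,\rho\rangle+\Psi(|\lambda|),
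\qquad\frac1{\log L}\max_\T|\bd|\to2|\rho|+2 .
\]
\item[(b)] Let $b$ be based, and suppose that $r\to1$ and $(1-r)L\to\infty$.
Then the Fourier coefficients $H_n=\int H(b(r\zeta))\zeta^{-n}dm$, $n\ge1$,
converge jointly in law to $n^{-1/2}g_n-2\rho/n$, where the $g_n$ are
independent standard complex Gaussian vectors in $\a^\C$.
\end{enumerate}
\end{theorem}

Modulo constants, the limit in (b) is $4\rho\log|1-\zeta|$ plus the $\a$-valued
free field with covariance $-2\log|\zeta-\zeta'|$.

We first set up the calculus of the factor $b$. Put
\[
\phi_+=b\,b(0)^{-1},\qquad\phi_0=b(0)b(0)^{-\sigma},\qquad\theta=b'b^{-1},\qquad
\tau_z=\Ad(b(z))\,\sigma\,\Ad(b(z))^{-1}.
\]
None of these depends on the normalization. Let $T$ be the Toeplitz operator
whose symbol is the Hermitian involution $S=\Ad(\phi)\Theta$ of $\g$. The loop
is generic exactly when $T$ is invertible; indeed the normalized factors of
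$\Ad(\phi)$ preserve the bracket, by Liouville's theorem, and so lift to $G$.
With $B=\Ad(b)$ we have $S=S^{-1}=B\Theta B^*$, and hence
$T^{-1}=B\Theta P_+B^*$. In particular $T^{-1}x=B\Theta B(0)^*x$ for constant
$x$. Lemma \ref{polynomial} applies to the columns of $b$ in any representation,
because $\phi^{-1}b=b^\sigma$. Since $|\Ad(g)^{-1}|=|\Ad(g)|$, it follows that,
for based $b$,
\begin{equation}\label{gap}
\|T^{-1}\|\le\sup|B|^2\le C\kappa\int_\T|B|^2dm,\qquad\sup|B|\le C\kappa\,\|T^{-1}\|^2 .
\end{equation}

Lift the flow $e^{t\eta}$ to based factors by requiring that $b(1)$ move to
$e^{t\eta(1)}b(1)$. The lift commutes with $K$, so (\ref{ibp}) remains valid.
For $\eta=k_zx-\bar k_zx^*$, with $x\in\g$, the derivative of $b$ is
\begin{equation}\label{variation}
\dot b=(k_zx-\bar l_zx^*)\,b-b\,\big(y-y(1)\big),\qquad
y=k_zY+\bar l_z\,\sigma Y,\quad Y=\Ad(b(z))^{-1}x .
\end{equation}
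To see this, note that the right side has no pole at $z$, that $y$ takes values
in $\g_0$ on $\T$, and that $\dot b(1)=\eta(1)b(1)$.

The next lemma is essentially due to Pickrell \cite{Pi1}. We give a proof in the
form which we need.

\begin{lemma}\label{tight}$\phantom{a}$
\begin{enumerate}
\item[(a)] Almost every loop is generic.
\item[(b)] The laws of $\phi_0$ and of $\max_{|z|\le1/2}|\Ad(\phi_+)|$ are tight
as $L\to\infty$.
\end{enumerate}
\end{lemma}

\begin{proof}
Every loop can be moved uniformly close to a constant, and so made generic, by a
product $e^{\eta_1}\cdots e^{\eta_n}$ from a fixed countable family. By the
analytic Fredholm theorem, $e^{t\eta_1}\cdots e^{t\eta_n}\gamma$ is then generic
for all small $t>0$. Lemma \ref{nullsets} gives (a).

Call $x\in\g$ \emph{special} if it is conjugate to a highest root vector of a
simple factor, and is scaled so that $x$ and $x^*$ belong to an
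$\mathfrak{sl}_2$-triple. The special vectors span $\g$. Let $(\cdot,\cdot)$ be
the multiple of the Killing form with $(x,x^*)=1$, so that
$[x,[x,y]]=-2(x,y)x$. Consider the flow of $\eta=\zeta^{-1}x-\zeta x^*$. Write
$\phi_+=\exp(\theta_1\zeta+\theta_2\zeta^2+\cdots)$ and $\tau=\tau_0$. Modulo
right translation by $G_0$, formula (\ref{variation}) gives
$\dot bb^{-1}=\eta-\Ad(\phi_+)(\zeta^{-1}x+\zeta\tau x)$. Expanding at $0$,
\[
\dot b(0)b(0)^{-1}=[x,\theta_1],\qquad
\dot\theta_1=-x^*-\tau x-[\theta_2,x]+\tfrac12[\theta_1,[\theta_1,x]].
\]
Let $a=(x,\theta_1)$ and $c=(x,\tau x)\in\R$. Then $Y=\Ad(b(0))^{-1}x$ satisfies
$\dot Y=-2aY$, and
\[
\dot a=-1-a^2-c,\qquad\dot c=-4c\Re a .
\]
So each of $a_\pm=\Re a\pm(c-(\Im a)^2)^{1/2}$ solves $\dot a_\pm=-1-a_\pm^2$,
which is a rotation of the Riemann sphere. As $a$ and $c$ are meromorphic in
$t$, this description persists across the nongeneric times. Thus
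$\max|a_\pm|>R$ only for a set of $t\in[0,\pi]$ of measure $O(1/R)$. By Lemma
\ref{wiener}(b), $W(A)^2\le C\,W(e^{-t\eta}A)$ for every event $A$. Averaging
over $t$ gives $W(\max|a_\pm|>R)\le CR^{-1/2}$.

Applying this to $x$ and $ix$, for $x$ in a basis, we get
$\E|\theta(0)|^{1/4}\le C$. Replacing $\zeta$ by $(\zeta-z)/(1-\bar z\zeta)$
gives the same bound for $\theta(z)$, uniformly in $|z|\le\frac34$. By
(\ref{poisson}), $\max_{|z|\le1/2}|\theta|$ is tight. Since
$\phi_+'=\theta\phi_+$, this proves the assertion about $\phi_+$.

It remains to see that $\tau=\Ad(\phi_0)\sigma$ is tight. If $\g$ is simple, the
special vectors fill out an irreducible complex cone which spans $\g$. So the
Hermitian form $(x,\tau x)$ is linearly determined by finitely many of the tight
variables $c$. Otherwise $\tau$ exchanges the two simple factors, and $c=0$. For
a special $x'$ in the other factor, put $a'=(x',\theta_1)$ and $c'=(x',\tau x)$.
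Then $\dot a'=-c'$ and $\dot c'=-2\bar ac'$. Integration gives
$c'(0)=\overline{a(0)}\,(a'(0)-a'(\pi/2))$, which is tight.
\end{proof}

For $\nu\in\a$ let $\xi_\nu(z)=\Ad(u(b(z)))\nu$. Fix a unit vector
$\lambda\in\a$, and put
\[
\xi=\xi_\lambda,\qquad\Phi=\langle\lambda,H(b)\rangle,\qquad Q=2\langle\lambda,\rho\rangle,
\qquad\beta_0=-Q,\qquad\mathcal C(z)=k_z(1).
\]
Write $\xi=\sum\xi^jx_j$ in a basis of special vectors, and define
$\nabla_z=\sum_j\xi^j(z)\,\partial_{k_zx_j}$.

\begin{lemma}\label{dualcalc} For the based factor,
\begin{align}
\nabla_z\langle\nu,H(b(w))\rangle&=\tfrac12\langle\xi(z),\xi_\nu(w)\rangle(k_z-l_z)(w)
-\langle\lambda,\nu\rangle\big(\tfrac12(k_z+l_z)(w)-k_z(1)\big),\label{dH}\\
\sum_j\partial_{k_zx_j}\big(\xi^j(z)F\big)&=\mathcal W_zF .\label{div}
\end{align}
In particular (\ref{kernel}) holds with
$\omega=\frac12(1+\langle\xi(z),\xi(w)\rangle)$.
\end{lemma}

\begin{proof}
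The operator $\partial_{k_zx}$ is the part of the variation (\ref{variation})
which is complex linear in $x$. A left variation $\dot b=\epsilon b$ changes
$\langle\nu,H(b)\rangle$ by $\Re\langle\epsilon,\xi_\nu\rangle$. A right
variation $\dot b=by$, with $y\in\a^\C+\n$, changes it by
$\Re\langle y,\nu\rangle$. If $x=\xi(z)$, then $Y\in\lambda+\n$. Since $\a$ and
$\n_0$ lie in $\g_0$, we also have $\sigma Y\in\lambda+\n$. This is the point at
which the noncompact dual enters, and (\ref{dH}) follows.

For (\ref{div}) we need the trace of the complex linear part of
$x\mapsto\dot\xi(z)$. Let $\n_z=\Ad(b(z))\n$, and let $\Lambda$ be the
orthogonal projection onto $\n_z^*$ followed by $-\mathrm{ad}\,\xi(z)$. Under
$\dot b(z)=\epsilon b(z)$ we have $\dot\xi=\Lambda\epsilon+(\Lambda\epsilon)^*$.
Evaluating (\ref{variation}) at $z$ gives
\[
\epsilon=z[x,\theta(z)]-\frac{|z|^2}{1-|z|^2}\,x^*+k_z(1)\,x+c\,\tau_zx
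\]
for a scalar $c$. The first term contributes $z$ times the trace of
$\mathrm{ad}\,\xi\,\mathrm{ad}\,\theta$ compressed to $\n_z^*$, which is
$\frac z2\langle\xi,\theta\rangle=z\partial_z\Phi$. Since $\tr\Lambda=Q$, the
second and third terms contribute $-Q|z|^2/(1-|z|^2)$ and $Qk_z(1)$. The last
term contributes a multiple of the trace of $x\mapsto(\Lambda\tau_zx)^*$. This
map has image in $\n_z$, and it kills $\n_z$ because $\tau_z\n_z=\n_z$. So its
trace is zero.
\end{proof}

The nongeneric loops can have real codimension one. We must therefore show that
they produce no boundary term when we integrate by parts.

\begin{proposition}\label{dualward}
Let $\varpi$ be a finite complex measure on $\{|z|\le r\}$, $r<1$. Let $F_z$ be
functionals of the based factor which are $C^1$ in the uniform norm. Assume that
they and their derivatives are bounded by a polynomial in $\sup|B|$, uniformly
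in $z$. Suppose that $\int|F_z|\,|d\varpi|$ and
$I=\Re\int\mathcal W_zF_z\,d\varpi$ are bounded functionals. Then
\[
\E I=\E\Re\int F_z\,\Sigma(k_z\xi(z))\,d\varpi .
\]
\end{proposition}

\begin{proof}
Here $L$ is fixed. We use two cutoffs. The first is $\chi=\chi_0(\Gamma/R)$,
where $\chi_0\in C_c^\infty(\R,[0,1])$ equals $1$ near $0$, and
$\Gamma=\log\int_\T|bv|^2dm$. By (\ref{dH}), $\nabla_z\chi=O(1/R)$ uniformly in
$|z|\le r$. The second is $\vartheta=\vartheta_0(\eps\|T^{-1}\|)$, where
$\vartheta_0$ decreases smoothly from $1$ to $0$ on $[\frac12,1]$.

Put $F_{nj}=\int z^n\xi^j(z)F_z\,d\varpi=O(r^n)$. By (\ref{gap}) and
(\ref{variation}), the functional $\vartheta\chi F_{nj}$ is admissible. Apply
(\ref{ibp}) to it with $\eta=\zeta^{-n}x_j$, sum over $n\ge1$ and $j$, and use
(\ref{div}). We obtain the required identity with $\vartheta\chi$ inserted, up
to $O(1/R)$ and the terms in which $\vartheta$ is differentiated. We will let
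$\eps\to0$ and then $R\to\infty$. Let $\bar\chi(\gamma)$ be the average of
$\chi$ over $K$. It suffices to show, for $\eta=\zeta^{-n}x-\zeta^nx^*$ with $x$
special, that
\begin{equation}\label{flux}
\E\,\bar\chi\,|\partial_\eta\vartheta|\le Cn^2,\qquad
\lim_{\eps\to0}\E\,\bar\chi\,|\partial_\eta\vartheta|=0 .
\end{equation}

First, $\bar\chi\to0$ when $\|T^{-1}\|\to\infty$ with $[\gamma]$ bounded.
Indeed, for $g\in UG_0$ we have $\int_K|gkv|^2dk\ge c\,|\Ad(g)|^2$, because
$2\rho$ dominates every root on the positive chamber. By (\ref{gap}), the mean
of the function $k\mapsto e^{\Gamma(bk)}$ tends to infinity. These functions lie
in a fixed finite dimensional space of real analytic functions on the connected
group $K$. Hence they tend to infinity in measure.

Second, let $g_t=\Ad(e^{t\eta})$. We claim that $\vartheta(e^{t\eta}\gamma)$ has
variation at most $Cn$ on $[0,1]$. The operator $T_t$ of $e^{t\eta}\gamma$ is
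unitarily equivalent to the compression of $S$ to $g_t^{-1}\mathsf H_+$. This
space is the sum of $\zeta^{2n}\mathsf H_+$ and a subspace of
$V=\zeta^{-2n}\mathsf H_+\ominus\zeta^{2n}\mathsf H_+$. The projection $\Pi_t$
onto that subspace is a trigonometric polynomial in $t$ of degree at most $4$.
If $E$ is not in the spectrum of $T_0$, then the compression of $S-E$ to
$\zeta^{2n}\mathsf H_+$ is invertible; let $M$ be its Schur complement on $V$.
Then $E$ is an eigenvalue of $T_t$ exactly when $\det(\Pi_tM\Pi_t+1-\Pi_t)=0$.
This determinant is a nonzero trigonometric polynomial of degree $O(n)$. So
$\vartheta$ takes almost every value $O(n)$ times, which proves the claim.

Finally, put $h=\bar\chi|\partial_\eta\vartheta|$ and $D_t=D_{\exp(-t\eta)}$. By
Lemma \ref{wiener}(c), $\|\dot D_t\|_1=\|\Sigma(\eta)\|_1$, so $D_t$ has a
version with $\E\sup_{0\le t\le1}D_t\le Cn$. We have
\[
\E h=\E\int_0^1D_t\,h(e^{t\eta}\gamma)\,dt\le\E\Big[\sup_tD_t\int_0^1h(e^{t\eta}\gamma)\,dt\Big].
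\]
By the two preceding paragraphs, the inner integral is at most $Cn$ and tends to
$0$ with $\eps$. This proves (\ref{flux}).
\end{proof}

\begin{proof}[Proof of Theorem \ref{dualtheorem}]
We begin with (b). Take $d\varpi=2\bar z^n\,dm\,d|z|/|z|$ on $\{|z|\le r\}$.
Then $\varpi$ annihilates radial functions, and
\[
\int z\partial_z\Phi\,d\varpi=r^n\langle\lambda,H_n\rangle,\qquad
\int k_z(w)\,d\varpi(z)=\frac{r^{2n}}{n\,w^n}\quad(|w|\ge r).
\]
For $|w|=r$ we have $k_z(w)-l_z(w)=z\delta/((w-z)(1-z\bar w))$, whose absolute
integral is $O(\delta\log(1/\delta))$. Let $F$ be a smooth function of finitely
many of the $H_j$, such that $F$, its gradient, and
$F\langle\lambda,H_n\rangle$ are bounded. Apply Proposition \ref{dualward} to
$F$ and $iF$, and use (\ref{dH}) and (\ref{score}). The result is
\[
\E\Big[F\,\Big\langle\lambda,H_n+\frac{2r^n\rho}n\Big\rangle\Big]
=\frac1n\,\E\Big\langle\lambda,\frac{\partial F}{\partial\bar H_n}\Big\rangle
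+O\Big(\|F\|_{C^1}\big(\delta\log\tfrac1\delta+(L\delta)^{-1/2}\big)\Big).
\]
Take $F=\bar y(1+|y|^2)^{-1/2}\chi_0(|y|/R)$, where
$y=\langle\lambda,H_n\rangle$, and let $R\to\infty$. This shows that $\E|H_n|$
is bounded, so the coefficients are tight. Any limit law satisfies the displayed
identity with $r=1$ and no error, for all compactly supported $F$. That is the
integration by parts formula which characterizes the stated Gaussian law.

For (a), let $\lambda$ be a dominant unit vector. Put
$h=2\langle\rho,H(b(0))\rangle$ and $\M=\E[e^{-h}\,\cdot\,]$, and replace $\Phi$
by $\Phi-\Phi(0)$. We check that this is a Ward system.

The new $\Phi$ is unchanged if $b$ is multiplied on the right by an element of
$\exp(\a+\n_0)$. By Harish-Chandra's change of variables formula on $K$
(\cite[Ch.~I, \S5]{He}), we may therefore compute with $b=b^ck$, where $b^c$ is
centered and $(\gamma,k)$ is distributed according to
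\begin{equation}\label{centered}
|b^c(0)kv|^{-1}\,dW(\gamma)\,dk .
\end{equation}
For $Z\in i\k$, the function $t\mapsto\log|e^{tZ}kv|$ is convex, and its
derivative at $0$ is $2\langle Z,\Ad(k)\rho\rangle=0$. So the density in
(\ref{centered}) is at most $1$, which gives property (1). Property (2) follows
from (\ref{CH}).

For (3), apply Proposition \ref{dualward} to $e^{-h}\chi_0(h/R)F_z$. Here $F_z$
is as in Lemma \ref{calculation}, with $f$ shifted by $c\ell s$, and
$d\varpi=\ell\delta r^{-2}dm\,ds$. That lemma shows that $I$ is bounded. By
(\ref{dH}),
\[
\nabla_zh=Qk_z(1)+O(1),\qquad\nabla_z\langle\lambda,H(b(0))\rangle=k_z(1)+O(1).
\]
So the weight $e^{-h}$ cancels the term $\mathcal C$ in (\ref{ward}), and the
subtraction of $\Phi(0)$ cancels it in (\ref{kernel}), in both cases up to
bounded terms. Letting $R\to\infty$ gives (\ref{W}) with $\mathcal R=0$.

Hypothesis (ii) of Proposition \ref{engine} holds because $\Phi(0)=0$. By Lemma
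\ref{tight}, $Y_1(0)=o(1)$. Also $\mathcal D\le1+Q$ for $\beta=1$, so (i)
follows from Lemma \ref{comparison}(a). The density in (\ref{centered}) is
bounded below when $\phi_0$ is bounded, and $\phi_0$ is tight. Hence the
conclusions of Proposition \ref{engine} hold for
$\langle\lambda,H(b^ck)\rangle$, in probability relative to $dW\,dk$.

By (\ref{CH}), we have
$\langle\lambda,H(b^c(\zeta)k)\rangle\le\langle\lambda,\bd(\zeta)\rangle$ for
all $k$. Since each $Kv_i$ spans its representation, there is a constant $C$
such that, for each $\zeta$, the two sides differ by at most $C$ on a set of $k$
of measure at least $\frac34$. Consequently
\[
\int_Ae^{\beta\langle\lambda,H(b^c(\zeta)k)\rangle}dk\asymp e^{\beta\langle\lambda,\bd(\zeta)\rangle}
\]
for every $A\subset K$ of measure at least $\frac12$. Take for $A$ the set of
$k$ where the conclusions of Proposition \ref{engine} hold to a given accuracy.
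This proves the first limit in (a) for $\beta\lambda$. It also shows that
$\max_\T\langle\lambda,\bd\rangle/\log L\to2\langle\lambda,\rho\rangle+2$.
Maximizing over a fine net of dominant unit vectors gives the second limit.
\end{proof}

\begin{remark}
In the group case $X=SU(N)$, take for $\lambda$ the functional $2q$ times the
first fundamental weight. In the parabolic range the exponent in (a) is
$q(q+N)(N-1)/N^2$. This is the Casimir exponent which appears for Dirac fermions
in a strongly disordered $SU(N)$ gauge field (\cite{MCW}, \cite{Ca}).
\end{remark}

\section{The Eigenfunctions}\label{Eigen}

In this section $U=U(N)$, and $X$ is the conjugacy class of a nonscalar
Hermitian matrix $S_0$, with any invariant metric. We write $S$ for the loop and
$T$ for its Toeplitz operator on $\mathsf H_+\otimes\C^N$. The essential
spectrum of $T$ is the spectrum of $S_0$. Fix a compact interval $J$ of positive
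length, lying strictly between two consecutive eigenvalues of $S_0$. Let
$\mathcal N$ be the number of eigenvalues of $T$ in $J$.

\begin{theorem}\label{eigentheorem}$\phantom{a}$
\begin{enumerate}
\item[(a)] Almost surely the eigenvalues of $T$ outside the spectrum of $S_0$
are simple. Moreover $\|\mathcal N\|_2\le CL$, and there is a $c>0$ such that
$W(\mathcal N\ge cL)\to1$.
\item[(b)] Choose one of the eigenvalues in $J$ uniformly at random, and let
$\psi$ be its eigenfunction, with $\int|\psi|^2dm=1$. Then, in probability as
$L\to\infty$,
\[
\frac1{\log L}\log\int_\T|\psi|^{2q}dm\to
\begin{cases}q(q-1)/N,&0<q\le\sqrt N,\\[2pt] 2q/\sqrt N-q/N-1,&q\ge\sqrt N,\end{cases}
\]
and $\max_\T|\psi|^2=L^{2/\sqrt N-1/N+o(1)}$.
\end{enumerate}
\end{theorem}

Below, eigenvalues are always taken outside the spectrum of $S_0$. The equation
$T\psi=E\psi$ says that $\varphi=(S-E)\psi$ lies in $\mathsf H_-$. So the row
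vector $\varphi^*$ extends to a holomorphic function $\tilde\varphi$ on $\D$
which vanishes at $0$. The function $\tilde\varphi\psi$ is real on $\T$, and
therefore
\begin{equation}\label{null}
\tilde\varphi\,\psi=0\quad\text{on }\D .
\end{equation}
This relation replaces the use of $\n_0$ in Section \ref{Dual}.

\begin{proof}[Proof of Theorem \ref{eigentheorem}(a)]
Let $\psi_1,\psi_2$ be orthonormal eigenfunctions with the same eigenvalue. Then
\[
\int\psi_1^*[\eta,S]\psi_2\,dm=\int\tr\eta\,(\varphi_2\psi_1^*-\psi_2\varphi_1^*)\,dm .
\]
The two matrix functions on the right are nonzero and have disjoint Fourier
supports. So the integral is nonzero for some $\eta$ in a fixed countable dense
family, and $e^{t\eta}$ splits the eigenvalue to first order. Apply Lemma
\ref{nullsets} to the set of loops for which a given rational interval contains
just one point of the spectrum, that point being an interior eigenvalue of a
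given multiplicity which is split by a given $\eta$. This proves simplicity.

Let $d$ be the distance from $E$ to the spectrum of $S_0$. On the spectral
subspace of $T$ for $[E-d/2,E+d/2]$, the Hankel operator $(1-P_+)S$ is bounded
below by $d/2$. Peller's characterization of Hankel operators in the Schatten
class $\mathfrak S_4$ (\cite[Ch.~6]{Pe}) now gives
\begin{equation}\label{count}
\mathcal N\le C\iint\frac{|S(\zeta)-S(\zeta')|^4}{|\zeta-\zeta'|^2}\,dm\,dm .
\end{equation}
By Lemma \ref{wiener}(a) and the boundedness of $S$, this has $L^2$ norm $O(L)$.
It is also $O([S]^4)$. Both bounds hold for any compact set disjoint from the
spectrum of $S_0$.

For the lower bound, let $E$ be interior to $J$, and let $e_1<E<e_2$ be
eigenvalues of $S_0$. Put $r=1-1/L$ and $B=(\zeta-r)/(1-r\zeta)$. Replace the
corresponding $2\times2$ block of $S_0$ by
\[
\begin{pmatrix}e_1+e_2-E&a\bar B\\ aB&E\end{pmatrix},\qquad a^2=(E-e_1)(e_2-E).
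\]
This is a loop in $X$. Its Toeplitz operator has the eigenvalue $E$, with unit
eigenfunction $(0,(1-r^2)^{1/2}(1-r\zeta)^{-1})$. Let $S^\alpha$ and
$\psi^\alpha$ be the rotations of this loop and eigenfunction by $\alpha\in\T$.
In the variable $L\arg(\zeta/\alpha)$, both $S^\alpha$ and the probability
measure $|\psi^\alpha|^2dm$ have limits as $L\to\infty$, while $S$ has unit
speed. Apply the support theorem and the ergodic theorem to stationary Brownian
motion on a half circle. They show that, for each $\eps>0$ and with probability
tending to $1$,
\[
\|(T-E)\psi^\alpha\|\le\|(S-S^\alpha)\psi^\alpha\|\le\eps
\]
for a set of $\alpha$ of measure at least $c(\eps)>0$. If $\eps$ is small, these
$\alpha$ satisfy $\|1_J(T)\psi^\alpha\|^2\ge\frac12$. The average over $\alpha$
of the projections onto $\psi^\alpha$ has norm $1-r^2$. Hence
$(1-r^2)\mathcal N\ge c(\eps)/2$.
\end{proof}

Now fix a simple eigenvalue $E$, with unit eigenfunction $\psi$, projection
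$\Pi$, and reduced resolvent $R=(T-E)^{-1}(1-\Pi)$. For a smooth
$\eta\colon\T\to\mathfrak{gl}_N$ put
\[
\psi_\eta=-RP_+[\eta,S]\psi+\Pi P_+\eta\psi .
\]
If $\eta$ is skew-Hermitian, the last term is an imaginary multiple of $\psi$,
and $\psi_\eta$ is the derivative of $\psi$ along $e^{t\eta}$ for a suitable
choice of phase. So, on functionals which do not depend on the phase,
$\partial_\eta$ acts by $\partial_\eta\psi=\psi_\eta$ and
$\partial_\eta\psi^*=(\psi_{-\eta^*})^*$. We have
$[\eta,S]\psi=\eta\varphi-(S-E)\eta\psi$. Since $k_z$ and $k_z\varphi$ lie in
$\mathsf H_-$, it follows that
\begin{equation}\label{dpsi}
\psi_{k_zx}=k_zx\,(\psi-\psi(z))+Ax\psi(z),\qquad\text{where }Av=RP_+(Sk_zv),\quad v\in\C^N .
\end{equation}
Thus $A$ is a holomorphic matrix function, depending on $z$. Let
$d\mu=|\psi|^2dm$, and let $\mathcal C$ be as in (\ref{kernel}).

\begin{lemma}\label{eigencalc} Let $0<|z|<1$.
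\begin{enumerate}
\item[(a)] $\tr A(z)=0$.
\item[(b)] Let $x=\psi(z)c$, where $c$ is a row vector, and let
$\partial=\partial_{k_zx}$. Then
\[
\partial\psi=k_z\,(x-\tr x)\psi+(\tr x)\,\mathcal C(z)\psi,\qquad
\partial\psi(w)^*=-l_z(w)\,\psi(w)^*x .
\]
\item[(c)] For the same $x$ we have $\partial E=0$. If the other eigenvalues
$E'$ are simple, then $\sum_{E'}|\partial E'|/|E'-E|\le C_z|c|$.
\end{enumerate}
\end{lemma}

\begin{proof}
For $E'\ne E$ near $E$, factor $S-E'=g_-g_+$. Since $\det(S-E')$ is constant on
$\T$, Liouville's theorem shows that $\det g_+$ is constant. By direct
substitution,
\[
(T-E')^{-1}P_+(Sk_zv)=k_z\big(1-g_+^{-1}g_+(z)\big)v .
\]
The matrix on the right has the traceless value $zg_+(z)^{-1}g_+'(z)$ at $z$.
Taking the constant term of the Laurent expansion at $E'=E$ proves (a).

If $x=1$, then $\psi_{k_z}=\mathcal C(z)\psi$ by definition. So (\ref{dpsi})
gives $A\psi(z)=\mathcal C(z)\psi-k_z(\psi-\psi(z))$. For $x=\psi(z)c$ we have
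$x\psi(z)=(\tr x)\psi(z)$, and the first formula in (b) follows. Now let
$\eta=-\bar k_zx^*$, which extends holomorphically to $\D$ as $-\bar l_zx^*$. By
(\ref{null}), the function $k_z\tilde\varphi\,\psi(z)$ has no pole at $z$, and
it vanishes at $0$. This says that $\eta\varphi\in\mathsf H_-$. Hence
$\psi_\eta=\eta\psi$, which is the second formula.

For any simple eigenvalue $E'$, with corresponding $\psi_1$ and $\varphi_1$,
first order perturbation theory gives
$\partial E'=-\tilde\varphi_1(z)\psi(z)\cdot c\psi_1(z)$. This vanishes for
$E'=E$, by (\ref{null}). On $\T$ we have
$\varphi_1^*\psi=\psi_1^*\varphi+(E-E')\psi_1^*\psi$, and $\psi_1^*\varphi$ has
only negative frequencies. Integration against $k_z$ gives
\[
\tilde\varphi_1(z)\psi(z)=(E-E')\int\psi_1^*k_z\psi\,dm .
\]
The Cauchy--Schwarz and Bessel inequalities now give (c).
\end{proof}

Choose a smooth $\chi$ with values in $[0,1]$, equal to $1$ on $J$, whose
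compact support avoids the spectrum of $S_0$. Define
\[
\M F=\frac1L\,\E\sum_E\chi(E)F(\psi),\qquad\Phi=\sqrt N\log(L|\psi|^2),\qquad
Q=\frac{N-1}{\sqrt N},\qquad\beta_0=\frac1{\sqrt N}.
\]
Note that $\beta_0^2+Q\beta_0=1$.

\begin{proposition}\label{eigenward}
The pair $(\M,\Phi)$ is a Ward system.
\end{proposition}

\begin{proof}
Property (1) follows from (\ref{count}). Property (2) holds with
$f=(S-E)^{-1}$ in Lemma \ref{polynomial}.

Let $G(\psi)$ be a smooth functional, independent of the phase, which is bounded
together with its derivative. Let $\vartheta\colon\R\to[0,1]$ be smooth, equal
to $0$ near $0$ and to $1$ outside $[-\eps,\eps]$, with
$|t\vartheta'(t)|\le\eps$. By (\ref{count}), the functional
\[
\sum_E\chi(E)\prod_{E'\ne E}\vartheta(E'-E)\ \psi_i(z)\overline{\psi_j(z)}\,G(\psi)
\]
is admissible; here subscripts denote components, and a multiple eigenvalue $E$
contributes zero. Apply (\ref{ibp}) with $\eta=k_ze_{ij}$, and sum over $i$ and
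$j$. The terms are as follows.
\begin{list}{$\bullet$}{}
\item By (\ref{dpsi}) and Lemma \ref{eigencalc}(a),
$\sum_i\partial_{k_ze_{ij}}\psi_i(z)=Nz\psi_j'(z)$.
\item By Lemma \ref{eigencalc}(b), differentiating $\overline{\psi_j(z)}$
contributes $-Nl_z(z)|\psi(z)|^2G$.
\item The remaining factors are differentiated by $\partial_{k_zx}$, with
$x=\psi(z)\psi(z)^*$. By Lemma \ref{eigencalc}(c), this kills $\chi(E)$, and the
derivative of the product is $O(\eps)$.
\end{list}
The eigenvalues are almost surely simple, so letting $\eps\to0$ gives
\begin{equation}\label{eigenibp}
\M\Big[NG\cdot\Big(z\psi(z)^*\psi'(z)-\frac{|z|^2|\psi(z)|^2}{1-|z|^2}\Big)+\partial_{k_zx}G\Big]
=\M\big[G\,\Sigma(k_zx)\big].
\end{equation}

Put $\nabla_z=N^{-1/2}|\psi(z)|^{-2}\partial_{k_zx}$. By Lemma
\ref{eigencalc}(b), formula (\ref{kernel}) holds with
\[
\omega(z,w)=\frac{|\psi(z)^*\psi(w)|^2}{|\psi(z)|^2|\psi(w)|^2}.
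\]
For $G=N^{-1/2}|\psi(z)|^{-2}F$, the integrand on the left of (\ref{eigenibp})
is $\mathcal W_zF$. So (\ref{W}) follows from Lemma \ref{calculation}, provided
that we may use the singular functional $G$ which corresponds to $F_z$.

To justify this, replace $|\psi|^2$ by $|\psi|^2+\eps$ in the definitions of
$\Phi$, $\nabla_z$ and $G$. Then (\ref{eigenibp}) applies. Let
$\nu=|\psi|^2/(|\psi|^2+\eps)$. The right side of (\ref{kernel}) is multiplied
by $\nu(z)\nu(w)$, and the second term in (\ref{eigenibp}) by $\nu(z)$. The
first term is still $F_z\,z\partial_z\Phi$, and so still gives an exact
derivative in $s$. After taking real parts, as in Lemma \ref{calculation}, all
the other terms on the left are bounded uniformly in $\eps$. We integrate in $s$
and let $\eps\to0$ by dominated convergence.
\end{proof}

\begin{proof}[Proof of Theorem \ref{eigentheorem}(b)]
We verify the hypotheses of Proposition \ref{engine}.

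For (i), take $\beta=1$, $c=0$ and $f(y)=e^{\beta_0y}$ in (\ref{W}). This is
allowed because $y_1$ is bounded above for fixed $L$. The coefficient of
$\mathcal R$ is $\beta_0f'-f''=0$, and that of $\mathcal A$ is $f''-f'\le0$. Put
\[
u(s)=\M e^{\beta_0y_1}=\E\sum_E\chi(E)\Big(\int_{|z|=r}|\psi|^{2\sqrt N}dm\Big)^{1/\sqrt N}.
\]
By Bessel's inequality, $\sum_E|\psi(z)|^2\le N/(1-|z|^2)$. Hence, by
(\ref{poisson}), the sum defining $u$ is at most $C\delta^{-2}$ for every loop.
In particular $u(0)\le C$. By (\ref{score}), outside an event of probability
$L^{-10}$ we have $\delta\Sigma_r\le C(\log L/L\delta)^{1/2}$. Therefore
\[
\frac1\ell\,u'(s)\le\Big(\beta_0(1+Q)+C\delta+C\Big(\frac{\log L}{L\delta}\Big)^{1/2}\Big)u(s)+\frac CL .
\]
It follows that $u(s)\le\exp(\beta_0(1+Q)s\ell+O(\ell^{2/3}))$, and Markov's
inequality gives (i).

For (ii) we work inward from the boundary, with $\beta=\beta_0$. Since
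$\int_\T e^{\beta_0\Phi}dm=L$, Lemma \ref{comparison}(c) gives
$Y_{\beta_0}(1)=1+o(1)$. Fix $0<s_0<1$ and $0<2\eps<(1-\beta_0)^2s_0$. Let $g$
increase smoothly from $0$ to $1$ on $[-2\eps,-\eps]$. The bound (\ref{weight})
used only (i). Where $g'(Y_{\beta_0}(s)-s)\ne0$, it gives
\[
\ell^{-1}\log(\delta\max p)\le-(1-\beta_0)^2s+2\eps+o(1),
\]
so that $\mathcal R=o(1)$ there, for each $s\in(s_0,1)$. Also
$\mathcal D-1\le\beta_0^2\mathcal R$. Thus (\ref{slow}), with $c=1$, gives
\[
\M\big[1-g(Y_{\beta_0}(s_0)-s_0)\big]\le\M\big[1-g(Y_{\beta_0}(1)-1)\big]+o(1)\to0 .
\]
So $Y_{\beta_0}(s_0)\ge s_0-2\eps>0$ outside a set whose measure tends to $0$.
This proves (ii).

Proposition \ref{engine}, with $\beta=q/\sqrt N$, now gives
\[
\int_\T|\psi|^{2q}dm=L^{\Psi(q/\sqrt N)-q/N+o(1)}
\]
in $\M$-measure, along with the formula for the maximum. In other words, the
expected number of eigenfunctions whose exponent is wrong by a fixed amount is
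$o(L)$. By part (a), the proportion of these tends to $0$ in probability.
\end{proof}

\begin{remark}
Suppose that $S_0^2=1$, so that $X$ is a Grassmannian. Then $T$ is the Lax
operator of the half-wave maps equation (\cite{GL}). It is also tied to the
Evens--Lu tensor. By \cite{CP} and \cite{Pi2}, that tensor is the compression
$\Omega$ of the Hilbert transform to the skew-Hermitian matrix functions which
anticommute with $S$. Given an eigenfunction, write $\psi=a+b$, where $Sa=a$ and
$Sb=-b$, and put
\[
V=\psi\varphi^*-\varphi\psi^*=2(ba^*-ab^*).
\]
The Hilbert transform of $V$ is $i(\psi\varphi^*+\varphi\psi^*)$. The part of
this which anticommutes with $S$ is $-2iE(ab^*+ba^*)$. Hence
$\Omega V=E\cdot iSV$, where $iS$ is the complex structure of $X$. By
(\ref{null}), $|V|$ is a constant multiple of $|\psi|^2$. So Theorem
\ref{eigentheorem} also gives the multifractal spectrum of these eigenvectors of
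the Poisson tensor at a Brownian loop.
\end{remark}

\end{document}
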